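\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{question}{Question}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\val}{val}

\begin{document}

\title{\textbf{Nonexistence of exact Lagrangian tori in Milnor fibers of rational singularities}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be the Milnor fiber of an isolated complete intersection singularity of dimension $n\geq2$. We prove that $M$ admits a cyclic dilation with $h=1$ if and only if the singularity is rational. In that case no closed exact Lagrangian submanifold of $M$, orientable or not, is a $K(\pi,1)$ space. For weighted homogeneous and Newton nondegenerate hypersurfaces this is optimal, since all the remaining Milnor fibers contain exact Lagrangian tori. We also show that the Milnor fiber of a hypersurface singularity admits a dilation exactly when the singularity is compound Du Val. The main step compares the growth of the Gutt--Hutchings capacities of the Milnor tube with the return time of its Reeb flow to $M$.
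\end{abstract}

\section{Introduction}

\subsection{Overview}

Gromov \cite{gr} showed that $\C^n$ has no closed exact Lagrangian submanifolds. The Milnor fiber of an isolated singularity always has some, namely its vanishing spheres, and one would like to read off from the singularity which other topological types occur. For tori in complex dimension two, the answer is due to Ritter and Keating.

\begin{theorem}[\cite{ri,ke}]\label{theorem:surface}
The Milnor fiber of an isolated hypersurface singularity in $\C^3$ contains an exact Lagrangian torus if and only if the singularity is not simple.
\end{theorem}

In higher dimensions, obstructions come from the circle action on the symplectic cochain complex $\mathit{SC}^\ast(M)$ of a Liouville manifold $M$. A \textit{dilation}, as defined by Seidel--Solomon \cite{ss}, is a class in $\SH^1(M)$ which the BV operator sends to $1$. More generally, consider the equivariant complex $\mathit{SC}^\ast(M)\otimes\K[u^{-1}]$, where $\K[u^{-1}]=\K(\!(u)\!)/u\K[\![u]\!]$ and $|u|=2$. Following Zhou \cite{zh}, we say that $M$ has a \textit{$k$-dilation} if $1$ has a primitive in this complex involving only $1,u^{-1},\cdots,u^{-k}$. A $1$-dilation is the same as a dilation. Having a $k$-dilation for some $k$ is equivalent to having a \textit{cyclic dilation with $h=1$} in the sense of Li \cite{li1}.

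\begin{theorem}[\cite{li1}; see \cite{li2}, Theorem 1.4 and Remark 1.1]\label{theorem:cyclic}
A Liouville manifold with a cyclic dilation with $h=1$ contains no closed exact Lagrangian $K(\pi,1)$, orientable or not.
\end{theorem}

\begin{example}
Dilations exist in the Milnor fibers of triply stabilized singularities \cite{ss,se2} and of the surface singularities of types $A$ and $D$ \cite{el}. The Milnor fiber of $z_1^k+\cdots+z_{n+1}^k$ has a $(k-1)$-dilation when $k\leq n$ \cite{zh}. Further Brieskorn varieties are treated in \cite{zh}, and certain divisor complements in \cite{zh2}.
\end{example}

For double stabilizations, Li used homological mirror symmetry to obtain the following without constructing a dilation.

\begin{theorem}[\cite{li2}, Theorem 1.5]\label{theorem:Li}
The Milnor fiber of $z_1^2+z_2^2+z_3^{k_3}+\cdots+z_{n+1}^{k_{n+1}}$ contains no closed, orientable, exact Lagrangian $K(\pi,1)$.
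\end{theorem}

He conjectured that double stabilizations of invertible polynomials have dilations, and that Milnor fibers of log Kodaira dimension $-\infty$ have cyclic dilations with $h=1$ (\cite{li2}, Conjectures 5.1 and 5.2).

\subsection{New results}

We determine all the Milnor fibers of isolated complete intersection singularities to which Theorem \ref{theorem:cyclic} applies. The coefficient field $\K$ has characteristic zero, and $\mld(V,0)$ denotes the minimal log discrepancy of $V$ at the origin.

\begin{theorem}\label{theorem:main}
Let $(V,0)$ be an isolated complete intersection singularity of dimension $n\geq2$, with Milnor fiber $M$. The following are equivalent:
\begin{itemize}
\item[(i)] $(V,0)$ is a rational singularity;
\item[(ii)] all the Gutt--Hutchings capacities of the compact Milnor fiber $\ov M$ are finite;
\item[(iii)] $M$ admits a cyclic dilation with $h=1$.
\end{itemize}
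When they hold, $M$ admits a $k$-dilation for $k=n-\mld(V,0)$, and no closed exact Lagrangian submanifold of $M$ is a $K(\pi,1)$ space.
\end{theorem}

Double stabilizations are rational, so this contains Theorem \ref{theorem:Li} and removes its orientability assumption. In the two standard classes of hypersurface singularities the hypothesis cannot be weakened, and Theorem \ref{theorem:surface} extends to all dimensions.

\begin{theorem}\label{theorem:tori}
Let $M$ be the Milnor fiber of an isolated hypersurface singularity of dimension $n\geq2$ which is weighted homogeneous or Newton nondegenerate. If the singularity is not rational, then $M$ contains an exact Lagrangian torus.
\end{theorem}

An isolated hypersurface singularity of degree $d$ for positive weights $w_i$ is rational exactly when $\sum w_i>d$ \cite{fl}. This gives a complete answer for Brieskorn--Pham polynomials.

\begin{corollary}
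Let $M=\{z_1^{k_1}+\cdots+z_{n+1}^{k_{n+1}}=1\}$, with $n\geq2$. If $\sum1/k_i>1$, then $M$ contains no closed exact Lagrangian $K(\pi,1)$. If $\sum1/k_i\leq1$, it contains an exact Lagrangian torus.
\end{corollary}

\begin{remark}
If $f$ is weighted homogeneous and $\sum w_i\leq d$, the residue form on $\{f=1\}$ has at most logarithmic poles at infinity, so the log Kodaira dimension is nonnegative. Thus Theorem \ref{theorem:main} proves \cite{li2}, Conjecture 5.2 for all weighted homogeneous singularities.
\end{remark}

A hypersurface singularity is \textit{compound Du Val} if its intersection with some smooth three-dimensional germ is a Du Val singularity.

\begin{theorem}\label{theorem:cDV}
The Milnor fiber of an isolated hypersurface singularity of dimension $n\geq2$ admits a dilation if and only if the singularity is compound Du Val.
\end{theorem}

Every double stabilization is compound Du Val, so this proves \cite{li2}, Conjecture 5.1. The conclusion extends to arbitrary conic bundles over affine space.

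\begin{corollary}\label{corollary:conic}
Let $p$ be a nonconstant polynomial for which $0$ is a regular value. Then the affine variety $\{z_1z_2=p(z_3,\cdots,z_{n+1})\}$ admits a dilation.
\end{corollary}

The idea of the proof is easiest to see for a weighted homogeneous $f$. On the boundary of the ellipsoid $\ov X=E(d/w_1,\cdots,d/w_{n+1})$, the Reeb flow takes time $1$ to return to a page of the Milnor open book. Hence $\ov X$ contains the product of a small copy of $\ov M$ with a disc of area almost $1$. We show that if $M$ had no cyclic dilation with $h=1$, the capacities $C_k(\ov X)$ would have to grow at rate at least $1$. Their actual growth rate is $d/\sum w_i$, which is less than $1$ in the rational case. For a general singularity we replace the ellipsoid by a Milnor tube carrying a K\"ahler metric of Poincar\'e type, and bound the growth rate in terms of discrepancies.

Several ingredients have precedents. The passage from Reeb chords to embeddings is Mohnke's \cite{mo}, and the use of $\lim C_k/k$ as an embedding obstruction is due to Gutt--Hutchings \cite{gh}. Building on Cieliebak--Mohnke \cite{cm}, Faisal--Li \cite{fa} bound the minimal area of oriented \textit{Spin} aspherical Lagrangians by $\inf C_k/k$; for related bounds on Reeb chords see \cite{ca,fa}. Proposition \ref{proposition:product} is an analogue which produces a cyclic dilation. The relation between indices of Reeb orbits and discrepancies is McLean's \cite{mc2,mc3}, and his work shows that the contact structure on the link detects rationality.

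Section \ref{section:capacities} contains the Floer theory, and Section \ref{section:tube} constructs the contact form. Theorem \ref{theorem:main} is proved in Section \ref{section:argument}, and Theorems \ref{theorem:tori} and \ref{theorem:cDV} in Section \ref{section:sharp}. Section \ref{section:general} records what remains open. Appendix \ref{section:A} proves an algebraic statement needed for (iii)$\Rightarrow$(i).

\section{Capacities}\label{section:capacities}

We write $\ov X$ for a Liouville domain, $X$ for its completion, and $\varepsilon\ov X$ for the domain with its Liouville form multiplied by $\varepsilon$. All canonical bundles are trivialized. An \textit{exact embedding} has codimension zero and preserves the Liouville form up to an exact form. Deformation equivalent Liouville domains have exact symplectomorphic completions (\cite{ce}, Proposition 11.8). The disc of area $a$ is denoted by $D(a)$.

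\subsection{Growth of capacities}

Let $\mathit{HF}^\ast_{S^1}(\ov X,\tau)$ be the equivariant Floer cohomology of a Hamiltonian of slope $\tau$. Continuation from a small positive slope gives a $\K[u]$-linear map
\[
\iota^X_\tau:H^\ast(X;\K)\otimes\K[u^{-1}]\rightarrow\mathit{HF}^\ast_{S^1}(\ov X,\tau).
\]
The Gutt--Hutchings capacities are $C_k(\ov X)=\inf\{\tau\mid\iota^X_\tau(u^{1-k})=0\}$. We use the following properties.
\begin{itemize}
\item[(C1)] $C_k$ is nondecreasing in $k$, is monotone under exact embeddings, and satisfies $C_k(\varepsilon\ov X)=\varepsilon C_k(\ov X)$ (\cite{gh}, Theorem 1.24). In particular its finiteness depends only on $X$. It is finite for balls, and $C_k(D(a))=ka$.
\item[(C2)] Suppose that $\dim X=2N$ and that $\partial\ov X$ is simply connected and nondegenerate. If $C_k(\ov X)$ is finite, it is the period of a closed Reeb orbit of Conley--Zehnder index $2k+N-1$ (\cite{gh}; \cite{ko}, Proposition 2.7).
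\item[(C3)] $C_1(\ov X)<\infty$ if and only if $X$ has a cyclic dilation with $h=1$. This means that the connecting homomorphism sends some $x\in\SH^{-1}_{S^1,+}(X)$ to $1$. If moreover $u^{k+1}x=0$, then $X$ has a $k$-dilation (\cite{zh}, Sections 1.1 and 2.2).
\end{itemize}

Write $\mathcal A(\gamma)$ for the period of a closed Reeb orbit and $\hat\mu(\gamma)$ for its mean index.

\begin{lemma}\label{lemma:growth}
Suppose that $\dim X=2N$, that $\partial\ov X$ is simply connected, and that for some $\kappa>0$ every closed Reeb orbit satisfies $\hat\mu(\gamma)\geq2\kappa\mathcal A(\gamma)$. If $C_k(\ov X)$ is finite, then $C_k(\ov X)\leq(k+N-1)/\kappa$.
\end{lemma}

\begin{proof}
Approximate the contact form by nondegenerate ones. Their capacities converge to $C_k(\ov X)$ by (C1). The mean index and the Conley--Zehnder index differ by at most $N-1$, so the orbits given by (C2) have mean index at most $2k+2N-2$. A subsequence of them converges to an orbit of period $C_k(\ov X)$. It satisfies the same bound, because the mean index is continuous.
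\end{proof}

\subsection{Products with a disc}

\begin{proposition}\label{proposition:product}
Let $\ov M$ be a simply connected Liouville domain, and suppose that $\ov M\times D(a)$ embeds symplectically, with codimension zero, in the interior of $\ov X$. If $\limsup_k C_k(\ov X)/k<a$, then $C_j(\ov M)<\infty$ for every $j$.
\end{proposition}

\begin{proof}
Fix $j$. By hypothesis there are $k$ and $\tau>C_k(\ov X)$ such that $l:=\lfloor\tau/a\rfloor\leq k-j$. We may assume that $\tau/a\notin\mathbb Z$ and that $\tau$ is not a Reeb period of $\partial\ov M$. Choose $b>a$ with $l<\tau/b$.

\textit{Step 1: Floer data.} Let $r$ be the radial coordinate of $M$, extended by zero over the skeleton. Let $y$ be the coordinate on $\C$, and put $q=\pi|y|^2$. Choose a convex smoothing
\[
G(r,q)\geq\max(q/a,\ r+q/b)
\]
which is homogeneous of degree one and equals the maximum in conical neighborhoods of the two axes. Convexity gives $\partial_rG\geq0$ and $1/b\leq\partial_qG\leq1/a$. The set $\ov P=\{G\leq1\}\subset\ov M\times D(a)$ is a Liouville domain with completion $M\times\C$ and radial coordinate $G$. By (C1), $C_k(\ov P)<\tau$.

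To a positive Hamiltonian $H$ on $M$ which equals $\sigma r$ near infinity, we associate
\[
H^P=G(H,\sigma q).
\]
Here $H$ may depend on time and on the parameters of the Borel construction. The function $H^P$ equals $\sigma G(r,q)$ outside a compact set, and equals $H+\nu q$ near $M\times\{0\}$, where $\nu=\sigma/b$. In time one its flow preserves $q$ and rotates $y$ by between $\sigma/b$ and $\sigma/a$ turns. If $\sigma$ is either $\tau$ or a small number $\varepsilon$, this interval contains no integer, so all $1$-periodic orbits lie in $M\times\{0\}$. Monotone homotopies of $(H,\sigma)$ give monotone homotopies of $H^P$.

We use almost complex structures which are of contact type at infinity and equal to $J_M\oplus i$ near $M\times\{0\}$. The two requirements are compatible if we normalize the contact type conditions to be $dr\circ J_M=-(4\pi/b)\theta_M$ and $dG\circ J=-(4\pi/b)\theta_P$, where $\theta_M$ and $\theta_P$ are the Liouville forms.

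\textit{Step 2: all trajectories lie in $M\times\{0\}$.} Consider a solution of a Floer equation or of a monotone continuation equation for these data, possibly parametrized. Wherever it is close to $M\times\{0\}$, its second component satisfies
\begin{equation}\label{eq:normal}
\partial_sy+i\partial_ty+2\pi\nu(s)y=0.
\end{equation}
Here $\nu(s)$ equals a nonintegral constant $\nu_\pm$ for $\pm s\gg0$, and $\nu_-\geq\nu_+$. Suppose that $y\not\equiv0$. The function $\exp(2\pi\int\nu\,ds)\,y$ is holomorphic wherever (\ref{eq:normal}) holds, so the zeros of $y$ are isolated and count positively. On the two ends, $y$ is a sum of decaying modes $e^{2\pi(m-\nu_\pm)s+2\pi imt}$. Its winding number is therefore less than $\nu_+$ for $s\gg0$, and greater than $\nu_-$ for $s\ll0$. This makes the number of zeros negative, a contradiction.

\textit{Step 3: reduction to split Hamiltonians.} For constant $\nu\notin\mathbb Z$, the operator in (\ref{eq:normal}) is complex linear and invertible. Regular trajectories in $M$ are then regular in $M\times\C$. Hence, for $\sigma\in\{\varepsilon,\tau\}$, the equivariant complex of $H^P$ is that of $H$ with degrees lowered by $2\lfloor\nu\rfloor$. It is also the complex of the split Hamiltonian $H+\nu q$ with the split almost complex structure.

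For the continuation from $\varepsilon$ to $\tau$, the operator is injective with a cokernel of complex dimension $l$. We achieve transversality by adding a small generic Hamiltonian term which is linear in $y$ and supported in a bounded interval of $s$. We cut this term off outside a compact neighborhood, in the split region, of the images of all unperturbed trajectories. Only finitely many moduli spaces matter in a given degree. By Step 2 and Floer compactness, for a small enough perturbation all their elements stay where the data are split and the cutoff equals one. The same holds for the globally split equation, because (\ref{eq:normal}) is linear and injective. So the moduli spaces of the two problems coincide, and $\iota^P_\tau$ is the continuation map between the split Hamiltonians with slopes $(\sigma,\nu)=(\varepsilon,\varepsilon/b)$ and $(\tau,\tau/b)$.

\textit{Step 4: the split continuation map.} For split data the maximum principle applies to each factor, so we may factor this map through the slopes $(\varepsilon,\tau/b)$. The second of the resulting maps is $\iota^M_\tau$. For the first, take $H$ to be a small Morse function, with data on $M$ independent of all parameters. The $M$-component of a solution is then a Morse trajectory which can be translated freely, so it is constant for rigid solutions. Thus the first map is $\mathrm{id}\otimes\iota^{D(b)}_\tau$.

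The map $\iota^{D(b)}_\tau$ is a $\K[u]$-linear endomorphism of $\K[u^{-1}]$ of degree $2l$, hence is $c\,u^l$ for a scalar $c$. We have $c\neq0$ because $C_{l+1}(D(b))=(l+1)b>\tau$. Therefore
\[
0=\iota^P_\tau(u^{1-k})=c\,\iota^M_\tau(u^{1-(k-l)}),
\]
and $C_j(\ov M)\leq C_{k-l}(\ov M)\leq\tau$.
\end{proof}

The products will come from a version of Mohnke's construction \cite{mo}. A \textit{Liouville hypersurface} for a contact form $\alpha$ is a compact hypersurface with boundary $\ov F$ such that $(\ov F,\alpha|_{\ov F})$ is a Liouville domain.

\begin{lemma}\label{lemma:chord}
Let $\ov F\subset\partial\ov X$ be a Liouville hypersurface such that no Reeb trajectory of length in $(0,1]$ begins and ends on $\ov F$. For every $a<1$ there is $\varepsilon>0$ such that $\varepsilon\ov F\times D(a)$ embeds symplectically in the interior of $\ov X$.
\end{lemma}

\begin{proof}
Put $\theta=\alpha|_{\ov F}$. The Reeb flow embeds $\ov F\times[0,1]$ in $\partial\ov X$, with contact form $\theta+dt$. So $\ov X$ contains $(0,1)\times\ov F\times[0,1]$ with Liouville form $s(\theta+dt)$. Let $Z^s$ be the time $\log s$ Liouville flow of $\ov F$. On $Z^\varepsilon(\ov F)\times(\varepsilon,1)\times(0,1)$, the map $(x,s,t)\mapsto(s,Z^{1/s}(x),t)$ pulls this form back to $\theta+s\,dt$. The rectangle contains a disc of area $a$ once $\varepsilon<1-a$.
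\end{proof}

\section{The Milnor tube}\label{section:tube}

\subsection{Milnor fibers}\label{section:setup}

We normalize $d^c=-\frac1{4\pi}d\circ J$, so that $d^c\log|y|^2=d\arg y/2\pi$ on $\C$. We write $\widetilde\max$ for a regularized maximum. It preserves (strict) plurisubharmonicity and commutes with adding the same function to both arguments. It lies between $\max$ and $\max+1$, and equals $\max$ when the arguments differ by at least $1$.

\begin{lemma}\label{lemma:Stein}
Let $(\ov F,d^c\chi)$ be a Stein domain and $\chi'$ a strictly plurisubharmonic function on $\ov F$. If a regular sublevel set $\ov F'$ of $\chi'$ lies in the interior of $\ov F$, then $(\ov F',d^c\chi')$ embeds exactly in the completion $F$.
\end{lemma}

\begin{proof}
Choose $\chi_0$ strictly between $\max_{\ov F'}\chi$ and $\chi(\partial\ov F)$. For large $C$, the function $\widetilde\max(\chi',C(\chi-\chi_0))$ equals $\chi'$ near $\ov F'$ and $C(\chi-\chi_0)$ near $\partial\ov F$. Linear interpolation with $\chi$ is a deformation of Stein structures on $\ov F$.
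\end{proof}

Write $V=\{f_1=\cdots=f_c=0\}\subset\C^{n+c}$. By finite determinacy we may take the $f_i$ to be polynomials. For a general choice of generators, $W=\{f_1=\cdots=f_{c-1}=0\}$ has at most an isolated singularity at $0$ \cite{lo}. Put $N=n+1=\dim W$ and $f=f_c|_W$. Near the origin, $f$ has no critical points on $W\setminus\{0\}$, and the residue $\Omega$ of the standard volume form is a holomorphic volume form there. For hypersurfaces, $W=\C^N$.

For a prime divisor $E$ over $W$, let $A(E)=1+\ord_E\Omega$ be its log discrepancy. A Gorenstein singularity is rational if and only if it is klt, and $V$ is klt if and only if the pair $(W,V)$ is plt (\cite{km}, Corollary 5.24 and Theorem 5.50). Therefore
\begin{equation}\label{eq:rational}
(V,0)\text{ is rational}\iff A(E)>\ord_Ef\ \text{ for every }E\text{ with center }0.
\end{equation}

Near the origin, the closure of the critical set of $(f,|z|^2):W\setminus\{0\}\rightarrow\C\times\mathbb R$ meets $V$ only at $0$. By the \L ojasiewicz inequality, there are a positive integer $K$ and $\rho_0>0$ such that this map is a submersion wherever $0<|z|\leq\rho_0$ and $|f|\leq|z|^K$. The Stein domains
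\[
\ov M(\delta,\rho)=\{z\in W\mid f=\delta,\ |z|\leq\rho\},\qquad 0<|\delta|\leq\rho^K,\quad\rho\leq\rho_0,
\]
with Liouville form $d^c|z|^2$, are then all deformation equivalent. Any of them represents the Milnor fiber $\ov M$. By \cite{ha}, $\ov M$ is simply connected because $n\geq2$, and the link of $W$ is simply connected because $N\geq3$.

\subsection{A metric of Poincar\'e type}

For the rest of this section, $V$ is rational. Let $\mathfrak m$ be the maximal ideal of $0\in W$, and put $\mathfrak a=(f)+\mathfrak m^{4K}$. Choose a log resolution $Y\rightarrow W$ of $\mathfrak{ma}$ which is the blow-up of an $\mathfrak m$-primary ideal $\mathfrak b$, with generators $g_j$. Let $E_i$ be the components of the fiber over $0$. Denote the orders of $\mathfrak m$, $\mathfrak a$, $\mathfrak b$ along $E_i$ by $e_i$, $m_i$, $b_i$, and put $A_i=A(E_i)$. These are positive integers, and (\ref{eq:rational}) gives $A_i\geq m_i+1$.

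We work on a compact neighborhood $U$ of $\bigcup E_i$. Put $t_i=-\log\|s_i\|^2$, where $s_i$ is the canonical section of $\mathcal O(E_i)$ and $\|\cdot\|$ is a Hermitian metric, and let $|t|=\max t_i$. Fix $\eta>0$ with $\eta b_i<e_i$ and $2\eta e_i<1$ for all $i$. Define
\begin{align*}
\beta&=\log\textstyle\sum|g_j|^2+|z|^2,&
\chi&=\log|z|^2+\eta\left(\beta-\textstyle\sum\log t_i\right),\\
\psi&=\widetilde\max\left(\log|f|^2,4K\log|z|^2\right),&
\Phi&=\psi+\eta\chi.
\end{align*}
Say that a function has \textit{type} $(\ell_i)$ if it is the sum of $-\sum\ell_it_i$, a linear combination of the $\log t_i$, and a smooth function on $U$. The three ideals are invertible on $Y$. Hence $\log|z|^2$, $\psi$, $\chi$ and $\Phi$ have types $(e_i)$, $(m_i)$, $(e_i+\eta b_i)$ and $(\lambda_i)$, where
\begin{equation}\label{eq:lambda}
\lambda_i=m_i+\eta(e_i+\eta b_i)<m_i+1\leq A_i.
\end{equation}

The form $dd^c\beta$ extends to a K\"ahler form on $U$, and each $dd^ct_i$ extends smoothly. Scale the Hermitian metrics so that $t_i\geq1$ and $dd^c\beta-\sum dd^ct_i/t_i\geq\frac12dd^c\beta$. Then $\chi$ and $\Phi$ are strictly plurisubharmonic away from the origin, and
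\begin{equation}\label{eq:omega}
\omega:=dd^c\Phi=\omega_0+\eta^2\sum_i\left(\frac{dt_i\wedge d^ct_i}{t_i^2}-\frac{dd^ct_i}{t_i}\right),
\end{equation}
where $\omega_0\geq\eta^2dd^c\beta$ is smooth on $U$. This is a metric of the kind introduced by Carlson--Griffiths \cite{cg}. In the rest of this section, gradients and norms of tensors refer to $\omega$.

\begin{lemma}\label{lemma:estimate}
Let $h$ and $h'$ have types $(\ell_i)$ and $(\ell_i')$, and put $\Gamma=4\pi/\eta^2$. Then $|\nabla h|+|\nabla^2h|=O(|t|)$, and
\begin{equation}\label{eq:inner}
\langle\nabla h,\nabla h'\rangle=\Gamma\sum_i\ell_i\ell_i't_i^2+O(|t|).
\end{equation}
Formula (\ref{eq:inner}) also holds for $h'=\log|\Omega|^2$, with $\ell_i'=A_i$.
\end{lemma}

\begin{proof}
We use the quasi-coordinates of \cite{kb}. Cover $U$ by finitely many charts in which, after relabelling, the divisors present are $E_i=\{y_i=0\}$ for $i\leq p$, and the other $t_i$ are bounded. Around a point $y^0$ off the divisors, where $t_i$ takes the value $t_i^0$, introduce coordinates $\zeta$ by
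\[
y_i=y_i^0\exp(t_i^0\zeta_i)\quad(i\leq p),\qquad y_i=y_i^0+\zeta_i\quad(i>p).
\]
All estimates are made at $\zeta=0$ and are uniform in $y^0$.

A smooth function on $U$ has bounded $\zeta$-derivatives, and those involving $\zeta_i$ with $i\leq p$ are $O(e^{-t_i/3})$. For $i\leq p$, the function $t_i$ is the sum of $-2t_i^0\operatorname{Re}\zeta_i$, a constant, and a smooth function on the chart. It follows from (\ref{eq:omega}) that in the coordinates $\zeta$ the metric is uniformly equivalent to the Euclidean one and has bounded first derivatives. Thus $|\nabla t_i|+|\nabla^2t_i|=O(t_i)$, while $\log t_i$ and smooth functions on $U$ have bounded gradient and Hessian. This proves the first assertion.

Let $\xi_i=\partial/\partial\operatorname{Re}\zeta_i$, with $i\leq p$. Up to errors $O(e^{-t_i/3})$, we have $dt_j(\xi_i)=-2\delta_{ij}t_i$ and $dt_j(J\xi_i)=0$, and the contraction of $\xi_i$ with a smooth form vanishes. So (\ref{eq:omega}) gives $\langle\xi_i,\cdot\rangle=-2\,dt_i/(\Gamma t_i)+O(e^{-t_i/3})$. Consequently
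\[
\nabla t_i=-\tfrac12\Gamma t_i\xi_i+O(1),\qquad\langle\nabla t_i,\nabla t_j\rangle=\Gamma\delta_{ij}t_i^2+O(|t|),
\]
which implies (\ref{eq:inner}). Finally, $\Omega$ is the product of $\prod_{i\leq p}y_i^{A_i}\,d\zeta_1\wedge\cdots\wedge d\zeta_N$, a constant, and a holomorphic unit on the chart. Hence $\log|\Omega|^2+\sum A_it_i$ has bounded gradient.
\end{proof}

In particular, if all the $\ell_i$ and $\ell_i'$ are positive, then $\langle\nabla h,\nabla h'\rangle$ is positive and comparable to $|t|^2$ near the origin.

\subsection{Reeb dynamics}

Let $\Sigma=\{\psi=-T\}$ and $\alpha=d^c\Phi|_\Sigma$. Thus $\Sigma$ is the boundary of a Milnor tube with rounded corners, and $|t|$ is comparable to $T$ on it. Using (\ref{eq:lambda}), fix $\kappa$ with $1<\kappa<\min_iA_i/\lambda_i$.

\begin{proposition}\label{proposition:Reeb}
For all large $T$, $\alpha$ is a contact form with the following properties.
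\begin{itemize}
\item[(a)] $(\Sigma,\ker\alpha)$ is contactomorphic to the link of $W$, preserving coorientations.
\item[(b)] Every closed Reeb orbit satisfies $\hat\mu(\gamma)\geq2\kappa\mathcal A(\gamma)$.
\item[(c)] $\Sigma$ contains a Liouville hypersurface $\ov F$ such that $\ov M$ embeds exactly in $F$, and no Reeb trajectory of length in $(0,1]$ begins and ends on $\ov F$.
\end{itemize}
\end{proposition}

\begin{proof}
The Liouville vector field of $d^c\Phi$ is $\nabla\Phi/4\pi$. By Lemma \ref{lemma:estimate}, it is transverse to the compact hypersurfaces $\{(1-\sigma)\psi+\sigma\Phi=-T\}$ for $0\leq\sigma\leq1$, so $d^c\Phi$ restricts to a contact form on each. For $\sigma=1$ its kernel is the field of complex tangencies. By the same lemma the hypersurfaces $\{(1-\sigma)\Phi+\sigma\log|z|^2=-T\}$ are smooth, and they are strictly pseudoconvex. The last of them is the link, so Gray stability proves (a).

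The Hamiltonian vector field of $\psi$ is $X_\psi=J\nabla\psi$, and $\alpha(X_\psi)=\langle\nabla\Phi,\nabla\psi\rangle/4\pi$ is comparable to $T^2$. The Reeb field $R=X_\psi/\alpha(X_\psi)$ therefore satisfies, for any function $h$,
\begin{equation}\label{eq:Reeb}
|R|=O(1/T),\qquad d^ch(R)=\frac{\langle\nabla h,\nabla\psi\rangle}{\langle\nabla\Phi,\nabla\psi\rangle}.
\end{equation}

Let $\gamma$ be a closed Reeb orbit. Since $\Sigma$ is simply connected, we may use $\Omega$ to define its index. The linearized flow of $X_\psi$ preserves the flag $\mathbb RR\subset T\Sigma\subset TW$. It acts by positive scalars on the two outer quotients, and by the linearized Reeb flow on the middle one. So $\hat\mu(\gamma)$ is also the mean index of $\gamma$ as an orbit of $X_\psi$.

Choose a periodic unitary frame along $\gamma$ on which $\Omega$ is real and positive. In this frame the linearized flow is a product $Q\Psi$, where the unitary path $Q$ is Levi-Civita parallel transport. As the metric is K\"ahler, $\nabla X_\psi=J\nabla^2\psi$, so $\|\dot\Psi\Psi^{-1}\|\leq|\nabla^2\psi|=O(T)$. One circuit of $\gamma$ takes Hamiltonian time $O(\mathcal A(\gamma)/T^2)$. Also, $\nabla\Omega=\partial\log|\Omega|^2\otimes\Omega$ gives $d\arg\det Q=2\pi\,d^c\log|\Omega|^2$ along $\gamma$.

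The mean index is a homogeneous quasimorphism on the universal cover of $\mathit{Sp}(2N)$. On $Q$ it is the variation of $\frac1\pi\arg\det Q$, and on $\Psi$ it is $O(1+\int\|\dot\Psi\Psi^{-1}\|)$. Apply this to the $j$-fold cover of $\gamma$, divide by $j$, and let $j\rightarrow\infty$. We obtain
\[
\hat\mu(\gamma)=2\int_\gamma d^c\log|\Omega|^2+O(\mathcal A(\gamma)/T),
\]
with a constant independent of $\gamma$ and $T$. By (\ref{eq:Reeb}) and Lemma \ref{lemma:estimate},
\[
d^c\log|\Omega|^2(R)=\frac{\sum A_im_it_i^2}{\sum\lambda_im_it_i^2}+O(1/T)\geq\min_i\frac{A_i}{\lambda_i}-O(1/T).
\]
This proves (b).

For (c), put $\delta=e^{-T/2}$ and $\rho=\delta^{1/K}$. Choose a regular value $\chi_0\in(-T/K,1-T/K)$ of $\chi$ on $f^{-1}(\delta)$, and let $\ov F=\{f=\delta,\ \chi\leq\chi_0\}$. Since $0<\eta b_i<e_i$, near the origin we have
\[
2\log|z|^2\leq\chi\leq\log|z|^2.
\]
The second inequality shows that $\ov M(\delta,\rho)$ lies in the interior of $\ov F$. The first shows that $4K\log|z|^2\leq-2T+2K$ on $\ov F$, whereas $\log|f|^2=-T$ there. Hence $\psi=\log|f|^2$ near $\ov F$, so $\ov F\subset\Sigma$ and $\alpha|_{\ov F}=\eta\,d^c\chi|_{\ov F}$. Thus $\ov F$ is a Liouville hypersurface, and $\ov M$ embeds exactly in $F$ by Lemma \ref{lemma:Stein}.

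Consider a Reeb trajectory of length in $(0,1]$ starting on $\ov F$. Since $|R|=O(1/T)$ and $|\nabla\log|z|^2|=O(T)$, we have $4K\log|z|^2\leq-2T+O(1)$ along it. As $\psi=-T$ on the trajectory, $\psi=\log|f|^2$ in a neighborhood of it. Therefore
\[
\frac1{2\pi}d\arg f(R)=d^c\psi(R)=\frac{|\nabla\psi|^2}{|\nabla\psi|^2+\eta\langle\nabla\chi,\nabla\psi\rangle}\in(0,1).
\]
The argument of $f$ increases by an amount in $(0,2\pi)$, so the trajectory cannot end on $\ov F$.
\end{proof}

\section{The main argument}\label{section:argument}

We need two further results from the literature. A Liouville domain is \textit{$(1,\Lambda)$-uniruled} \cite{mc1} if the following holds. For every convex almost complex structure $J$, and every interior point near which $J$ is integrable, there is a nonconstant proper $J$-holomorphic curve in the interior through that point, with genus zero, vanishing first Betti number, and area at most $\Lambda$. The complex structure of a Stein domain is convex.

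\begin{theorem}[\cite{zh}, Theorem 3.27; \cite{mc1}]\label{theorem:uniruled}
A Liouville domain with a $k$-dilation is $(1,\Lambda)$-uniruled for some $\Lambda$. Every Liouville domain exactly embedded in it is $(1,\Lambda)$-uniruled with the same $\Lambda$.
\end{theorem}

The \textit{lower SFT index} of a Reeb orbit in a contact manifold of dimension $2n-1$ is $\mathit{CZ}-\frac12\dim\ker(P-\mathrm{id})+n-3$, where $P$ is the linearized return map on the contact hyperplane. It is lower semicontinuous under perturbations of the contact form \cite{mc2}.

\begin{theorem}[\cite{mc2}, Theorem 1.1]\label{theorem:mld}
Let $(V,0)$ be an isolated canonical singularity whose link has $H^1(\,\cdot\,;\mathbb Q)=0$. The supremum, over contact forms on the link, of the infimum of the lower SFT indices of their Reeb orbits equals $2\mld(V,0)-2$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
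(i)$\Rightarrow$(ii). We argue by induction on the number $c$ of equations, for all $n\geq2$ at once. If $c=0$, the Milnor fiber is a ball. Otherwise, (\ref{eq:rational}) shows that $W$ is klt, hence rational. By induction its Milnor fiber $X$ has finite capacities. The ideal contact boundary of $X$ is the link of $W$. By Proposition \ref{proposition:Reeb}(a), $X$ is therefore the completion of a Liouville domain $\ov X$ with boundary $(\Sigma,\alpha)$. Proposition \ref{proposition:Reeb}(b) and Lemma \ref{lemma:growth} give
\[
\limsup_{k\rightarrow\infty}\frac{C_k(\ov X)}k\leq\frac1\kappa<1.
\]
Choose $a\in(1/\kappa,1)$. By Proposition \ref{proposition:Reeb}(c) and Lemma \ref{lemma:chord}, $\varepsilon\ov M\times D(a)$ embeds in the interior of $\ov X$ for some $\varepsilon>0$. Proposition \ref{proposition:product} now gives (ii).

(ii)$\Rightarrow$(iii) is part of (C3).

(iii)$\Rightarrow$(i). Symplectic parallel transport for $f$, with respect to $dd^c|z|^2$, has bounded speed on the shell $\rho_0/2\leq|z|\leq\rho_0$. Fix a sufficiently small $\delta_0>0$. Any $\delta$ with $0<|\delta|\leq\delta_0$ is joined to $\delta_0$ by a path of length at most $5\delta_0$ in the punctured disc of radius $\delta_0$. Transport along this path embeds $\ov M(\delta,\rho_0/2)$ exactly in the fixed domain $\ov M(\delta_0,\rho_0)$. By Theorem \ref{theorem:uniruled}, all the domains $\ov M(\delta,\rho_0/2)$ are $(1,\Lambda)$-uniruled with one constant $\Lambda$.

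Apply this to their integrable complex structures. The resulting curves are simply connected and carry nonconstant bounded holomorphic functions, so they are discs. Proposition \ref{proposition:discs} and (\ref{eq:rational}) then show that $V$ is rational.

Now assume that the three conditions hold. The statement about Lagrangians follows from Theorem \ref{theorem:cyclic}. The link of $V$ is simply connected if $n\geq3$ and is a quotient of $S^3$ if $n=2$, so Theorem \ref{theorem:mld} applies. Its supremum is attained, because the indices take discrete values. For any $\tau$, a small nondegenerate perturbation of an optimal contact form satisfies
\[
\mathit{CZ}(\gamma)\geq2\mld(V,0)+1-n\qquad\text{whenever }\mathcal A(\gamma)\leq\tau.
\]
In characteristic zero, positive equivariant Floer cohomology is computed from one generator of degree $n-\mathit{CZ}(\gamma)$ for each good orbit $\gamma$. Put $k=n-\mld(V,0)$ and let $\tau\rightarrow\infty$. We find that $\SH^\ast_{S^1,+}(M)$ vanishes in degrees above $2k-1$. For the class $x$ in (C3), $u^{k+1}x$ has degree $2k+1$, so it is zero. Hence $M$ has a $k$-dilation.
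\end{proof}

\section{Tori and dilations}\label{section:sharp}

In this section $f$ is a polynomial on $\C^{n+1}$ with an isolated singularity at the origin, and $M_f$ is its completed Milnor fiber. The next lemma is a variant of the embeddings associated with adjacent singularities \cite{ke}.

\begin{lemma}\label{lemma:adjacent}
Fix positive integer weights $w_i$ and a positive integer $d$. Suppose that every monomial of $f$ has weighted degree at least $d$. Let $g$ be a polynomial whose monomials have weighted degree at most $d$, and for which $0$ is a regular value. If $\varrho$ is a regular value of $|z|^2$ on $g^{-1}(0)$, then $\ov Z=\{g=0,\ |z|^2\leq\varrho\}$ embeds exactly in $M_f$.
\end{lemma}

\begin{proof}
Within a Milnor ball, the zero set of a small polynomial perturbation of a singularity is deformation equivalent to the Milnor fiber whenever it is smooth. This is because the perturbations with singular zero set form a proper analytic subset, whose complement is connected.

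Write $g=\sum_{j\leq d}g_j$ as a sum of weighted homogeneous parts, and put $f_\tau=f+\tau g_d$. Outside a finite set $S\subset\C$, the germs of $f_\tau$ at the origin have at most isolated singularities and form a Whitney equisingular family \cite{te}. They therefore have a locally uniform Milnor radius, and their Milnor fibers are deformation equivalent. For small $\tau$ the Milnor fiber of $f_\tau$ embeds exactly in $M_f$, by the first paragraph. So it suffices to embed $\ov Z$ in $M_{f_\tau}$ for one large $\tau\notin S$.

The polynomial $\tilde f=f+\tau\sum_j\varepsilon^{d-j}g_j$ tends to $f_\tau$ as $\varepsilon\rightarrow0$. In the coordinates $x$ given by $z_i=\varepsilon^{w_i}x_i$,
\[
\tau^{-1}\varepsilon^{-d}\tilde f=g(x)+O(1/\tau)
\]
on compact sets, uniformly for $0<\varepsilon\leq1$. Fix $\tau$ large, then take $\varepsilon$ small, and add a tiny generic constant to $\tilde f$. The Stein domain $\{\tilde f=0,\ |x|^2\leq\varrho\}$ is then deformation equivalent to $\ov Z$. It lies in the interior of a domain deformation equivalent to the Milnor fiber of $f_\tau$, so Lemma \ref{lemma:Stein} applies.
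\end{proof}

\begin{proposition}\label{proposition:torus}
Suppose that, for some positive integer weights, every monomial of $f$ has weighted degree at least $\sum w_i$. Then $M_f$ contains an exact Lagrangian torus.
\end{proposition}

\begin{proof}
Apply Lemma \ref{lemma:adjacent} with $d=\sum w_i$, $g=z_1\cdots z_{n+1}-1$ and $\varrho>n+1$. On the torus $\{|z_1|=\cdots=|z_{n+1}|=1\}\cap\ov Z$, the Liouville form is $\frac1{2\pi}\sum d\arg z_i=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:tori}]
If $f$ is weighted homogeneous of degree $d$ and not rational, then $d\geq\sum w_i$, and Proposition \ref{proposition:torus} applies. If $f$ is Newton nondegenerate, the pair $(\C^{n+1},V)$ has a toric log resolution near the origin \cite{va}. When $V$ is not rational this pair is not plt, so some exceptional toric divisor $E$ has $A(E)\leq\ord_Ef$. The pair is plt away from the origin, so $E$ has center $0$ and corresponds to a vector $w$ of positive weights. Now $A(E)=\sum w_i$, and $\ord_Ef$ is the least weighted degree of a monomial of $f$. Hence Proposition \ref{proposition:torus} applies again.
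\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:cDV}]
Inversion of adjunction \cite{em} gives $\mld(V',0)\geq\mld(H,0)+1$ for a normal Cartier divisor $H\ni0$ on a normal local complete intersection $V'$. Du Val singularities have $\mld=1$. So a compound Du Val singularity has $\mld\geq n-1$, and in particular it is rational. Theorem \ref{theorem:main} then provides a $1$-dilation.

Suppose now that $f$ is not compound Du Val. If $n=2$ it is not rational, and Theorem \ref{theorem:main} excludes a dilation. Let $n\geq3$. We claim that, in suitable coordinates, all monomials of $f$ have weighted degree at least $d$, where $(w;d)$ is one of
\[
(1,\cdots,1;3),\qquad(2,1,\cdots,1;4),\qquad(3,2,1,\cdots,1;6).
\]
The first case holds if $f$ has no quadratic part. A quadratic part of rank at least two would give a section of type $A$. Otherwise we can write $f=z_1^2+p(z_2,\cdots,z_{n+1})$ with $\ord p\geq3$. If the cubic part of $p$ vanishes, we are in the second case. If it is nonzero and not a cube, a general section has type $D$. In the remaining case, Weierstrass preparation lets us write $p$ as a unit times $z_2^3+p_1z_2+p_0$, where $p_0,p_1$ are functions of $z_3,\cdots,z_{n+1}$. If $\ord p_1\leq3$ or $\ord p_0\leq5$, there is a section of type $E$. Otherwise we are in the third case.

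Put $B=\sum z_i^{d/w_i}$ and $Z=\{B=1\}$. Dilations pass to exactly embedded domains by Viterbo functoriality. By Lemma \ref{lemma:adjacent}, it is therefore enough to show that $Z$ has no dilation. In all three cases the weighted circle action on the link $S$ of $B$ is free. It is a Reeb flow whose simple orbits have mean index $2(\sum w_i-d)=2(n-2)$. The Morse--Bott spectral sequence \cite{se1,kk} converging to $\SH^\ast(Z)$ thus starts from
\[
H^\ast(Z;\K)\oplus\bigoplus_{j\geq1}H^{\ast+2j(n-2)}(S;\K).
\]
Since $S$ is $(n-2)$-connected, its cohomology lies in degrees $0$, $n-1$, $n$ and $2n-1$. For $n\geq4$, none of these equals $1+2j(n-2)$, so $\SH^1(Z)=0$. On the other hand $1\neq0$ in $\SH^0(Z)$, because $Z$ contains a Lagrangian sphere. So $Z$ has no dilation.

For $n=3$, $Z$ is the fiber of a Lefschetz fibration on $\{B+z_5^d=1\}$. By \cite{ss}, Section 7, a dilation on a fiber of real dimension at least four induces one on the total space. A dilation on $Z$ would therefore contradict the case $n=4$.
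\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:conic}]
Choose $m$ with $2m\geq\deg p$. Apply Lemma \ref{lemma:adjacent} with weights $(m,m,1,\cdots,1)$, degree $d=2m$, $f=z_1z_2+\sum_{i\geq3}z_i^{2m}$, $g=z_1z_2-p$, and $\varrho$ large. The singularity $f$ is compound Du Val, and a dilation on $M_f$ restricts to $\ov Z$.
\end{proof}

\section{Generalizations}\label{section:general}

Theorem \ref{theorem:main} also restricts Lagrangians which are not exact, since a cyclic dilation with $h=1$ is the hypothesis of Li's extension of Audin's conjecture \cite{li3}. For instance, his results now show that a closed, orientable, prime Lagrangian in the Milnor fiber of a three-dimensional rational isolated complete intersection singularity is a spherical space form or the product of a circle and a surface.

The characterizations of dilations above need no nondegeneracy assumption. Our construction of tori, however, uses coordinates in which the Newton polyhedron detects non-rationality. We do not know the answer to the following.

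\begin{question}
Does the Milnor fiber of every non-rational isolated hypersurface singularity contain an exact Lagrangian torus?
\end{question}

By Theorem \ref{theorem:main}, a counterexample could not be detected by Theorem \ref{theorem:cyclic}. We also leave open whether $n-\mld(V,0)$ is always the least $k$ for which a $k$-dilation exists. This is so for Fermat singularities by \cite{zh}, Theorem A, and for hypersurfaces with $\mld(V,0)\geq n-2$ by Theorem \ref{theorem:cDV}.

\appendix

\section{Holomorphic discs and discrepancies}\label{section:A}

We keep the notation of Section \ref{section:setup} and do not assume that $V$ is rational. The argument converts a sequence of discs into a formal deformation of a generic arc. It is related to the use of wedges in the Nash problem, as in \cite{dd}.

\begin{proposition}\label{proposition:discs}
Suppose that there are $\rho,\Lambda>0$ with the following property: every $p\in W\setminus V$ close to $0$ lies on a proper holomorphic disc in $\{z\in W\mid f(z)=f(p),\ |z|<\rho\}$ of Euclidean area at most $\Lambda$. Then $A(E)>\ord_Ef$ for every prime divisor $E$ over $W$ with center $0$.
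\end{proposition}

\begin{proof}
Put $m=\ord_Ef$. Choose rational functions $y_1,\cdots,y_N$ which are coordinates on a smooth model at a general point of $E$, with $E=\{y_1=0\}$. All these data are defined over a countable algebraically closed field $\Bbbk_0\subset\C$. Choose $e\in E(\C)$ generic over $\Bbbk_0$. Let $p_j\in W$ be the image of the point near $e$ with $y_1=1/j$ and $y_i=y_i(e)$ for $i\geq2$. Then $p_j\rightarrow0$, and $|g(p_j)|$ is comparable to $j^{-\ord_Eg}$ for every nonzero $g\in\Bbbk_0(W)$.

Parametrize a disc through $p_j$ as $\sum_ka_{j,k}t^k$, with $|t|<1$ and $a_{j,0}=p_j$. Properness and the area bound give
\[
\sum_k|a_{j,k}|^2=\rho^2,\qquad\pi\sum_kk|a_{j,k}|^2\leq\Lambda.
\]
So there is $k_0$ such that, for all large $j$,
\begin{equation}\label{eq:coefficient}
\sum_{1\leq k\leq k_0}|a_{j,k}|^2\geq\rho^2/2.
\end{equation}

\textit{A valued field.} Fix a nonprincipal ultrafilter. For a complex sequence $(x_j)$, let $\val(x)$ be the limit of $-\log|x_j|/\log j$ along the ultrafilter. The sequences with $\val>-\infty$, modulo those with $\val=+\infty$, form an algebraically closed valued field. It contains $\C$ and the elements $s^\gamma=(j^{-\gamma})$ for $\gamma\in\mathbb R$. Its residue characteristic is zero, so $\C$ extends to a coefficient field $\Bbbk$. By Kaplansky's theorem \cite{ka}, the field embeds in the Hahn series field $\mathbb H=\Bbbk(\!(s^{\mathbb R})\!)$, compatibly with $\Bbbk$, the $s^\gamma$ and the valuation. Let $\mathcal O\subset\mathbb H$ be the valuation ring.

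Evaluation at the points $p_j$ embeds $\Bbbk_0(W)$ in $\mathbb H$, with $y_1\mapsto s$, and $\val$ restricts to $\ord_E$. Let $D_1=s\,d/ds$. The numbers $y_2(e),\cdots,y_N(e)$ are algebraically independent over $\Bbbk_0$. Hence there are $\Bbbk_0$-derivations $D_2,\cdots,D_N$ of $\Bbbk$ with $D_iy_l(e)=\delta_{il}$, and we let them act on $\mathbb H$ coefficientwise. All these derivations satisfy
\begin{equation}\label{eq:derivation}
\val(D_ix)\geq\val(x).
\end{equation}
On $\Bbbk_0(W)$ they restrict to $y_1\partial_{y_1},\partial_{y_2},\cdots,\partial_{y_N}$.

Put $\mathcal R=\mathcal O[\![t]\!]$. The Gauss valuation $\val(\sum x_kt^k)=\inf_k\val(x_k)$ on $\mathcal R[1/s]$ is additive on products, being the limit of the valuations $\min_k(\val(x_k)+k\varepsilon)$ as $\varepsilon\rightarrow0$. The ring $\mathcal R$ is preserved by $D_1,\cdots,D_N$ and by $D_0=\partial/\partial t$.

The coefficients $a_{j,k}$ are bounded, so they define $v=\sum v_kt^k\in\mathcal R^{n+c}$. This is an $\mathcal R$-point of $W$, and $f(v)=f(v_0)$ has valuation $m$. All coordinates of $v_0$ have positive valuation, because $E$ has center $0$. By (\ref{eq:coefficient}), some coordinate $z_l$ of some $v_k$ has valuation zero.

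\textit{Jacobians.} The vectors $D_0v,\cdots,D_Nv$ are tangent to $W$ at $v$, and $v_0$ is a smooth point of $W$. So we can define
\[
\Delta_i=\Omega(D_0v,\cdots,\widehat{D_iv},\cdots,D_Nv)\in\mathbb H[\![t]\!].
\]
We claim that $\Delta_i\in s^m\mathcal R$. For every maximal minor $\mu$ of the Jacobian matrix of $(f_1,\cdots,f_c)$, there is an identity $\mu\,\Omega=\pm df\wedge dz_I$ on $W$, where $I$ is the complementary set of $n$ indices. By (\ref{eq:derivation}), it follows that $\mu(v)\Delta_i\in s^m\mathcal R$.

Near the origin, these minors have no common zero on $W\setminus\{0\}$. The ideal they generate therefore contains $g\,\mathfrak m^q$, for some $q$ and some polynomial $g$ with $g(0)\neq0$. The constant term of $g(v)$ has valuation zero, so $g(v)$ is a unit of $\mathcal R$. Hence
\[
h(v)\Delta_i\in s^m\mathcal R\qquad\text{for all }h\in\mathfrak m^q.
\]
Taking $h=f^q$ shows that $\Delta_i\in\mathcal R[1/s]$. Taking $h=z_l^q$, for which $\val(h(v))=0$, then proves the claim.

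The constant term of $\Delta_0$ is $\Omega(y_1\partial_{y_1},\partial_{y_2},\cdots,\partial_{y_N})$, which has valuation $A(E)$. Thus $A(E)\geq m$. Suppose that equality holds. Then $s^{-m}\Delta_0$ is a unit of $\mathcal R$. Cramer's rule $\sum_i(-1)^i\Delta_iD_iv=0$ becomes
\[
\frac{\partial v}{\partial t}=\sum_{i=1}^Nr_iD_iv,\qquad r_i\in\mathcal R.
\]
Compare coefficients of $t^k$ and use (\ref{eq:derivation}). Induction on $k$ shows that all coordinates of every $v_k$ have positive valuation. This is a contradiction, so $A(E)>m$.
\end{proof}

\end{document}
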